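# Monic inversion for complete intersections over arbitrary Noetherian rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Das, Tikader and Zinna proved a monic inversion principle for ideals of height $n$ in $R[T]$, when $2n\ge \dim R+3$ and $R$ is a regular domain essentially of finite type over an infinite perfect field of characteristic $\ne2$. We prove it for every Noetherian ring and every projective $R[T]$-module of rank $n\ge3$, under a weaker numerical hypothesis. This includes an affirmative answer to Roitman's question on unimodular elements in all ranks $\ge 3$. The numerical hypothesis is sharp, and the examples showing this also disprove Murthy's complete intersection conjecture over every field.

## 1. Introduction

Rings are commutative. Projective modules are finitely generated of constant rank. We write $R(T)$ for the localization of $R[T]$ at the monic polynomials.

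**Question** ([DTZ]). Let $R$ be Noetherian of dimension $d$, and let $I=(f_1,\dots,f_n)+I^2$ be an ideal of $R[T]$ of height $n$. Suppose that $IR(T)$ has generators congruent to the $f_i$ modulo $I^2R(T)$. Does $I$ have generators congruent to the $f_i$ modulo $I^2$?

### Previous results

- Mandal [Ma1], building on Mohan Kumar [MK], gave an affirmative answer when $I$ contains a monic polynomial and $n\ge\dim R[T]/I+2$.
- Das, Tikader and Zinna [DTZ] did so under the hypotheses recalled in the abstract.
- Keshari and Tikader [KT] removed the perfectness hypothesis and allowed projective modules extended from $R$. They keep all the other hypotheses of [DTZ].
- Bhatwadekar and Keshari [BK, Proposition 4.9] treated regular domains containing a field, with $2n\ge d+3$, starting from the stronger datum of a surjection onto $I/I^2T$.
- For singular rings, further cases were known when $n=d\geq 3$. They include local rings and affine domains over algebraically closed fields of characteristic zero [D], affine $\overline{\mathbb F}_p$-algebras [BD], and certain real affine algebras (see [BD, §1.2]).

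The analogous problem for the unit ideal is Roitman's question: if $P$ is a projective $R[T]$-module and $P\otimes R(T)$ has a unimodular element, does $P$ have one? Roitman proved this for local $R$. It is also known in the following cases:

- the rank is $d$ and $R$ contains an infinite field [BS3];
- the rank is $d$, the determinant is trivial, and $R$ is a finitely generated ring in which some integer $\ge 2$ is invertible [BD];
- $R$ is a regular domain containing a field and $2\operatorname{rank}P\ge d+3$ [BK].

### New results

**Theorem A.** *Let $R$ be a Noetherian ring, $P$ a projective $R[T]$-module of rank $n\ge3$, and $I\subseteq R[T]$ an ideal with*
$$\dim R/(I\cap R)\le n-2 .$$
*If a surjection $\omega:P\to I/I^2$ lifts to a surjection $P\otimes R(T)\to IR(T)$, then it lifts to a surjection $P\to I$.*

There is no hypothesis on regularity, a base field, the characteristic or the height of $I$. The module $P$ need not be extended from $R$. The main step is the following theorem, which has no dimension hypothesis. Put $Y=T^{-1}$. Monic polynomials are units in $R((Y))$, so there is a map $R(T)\to R((Y))$.

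**Theorem B.** *Let $R$ be any ring, $J\subseteq R$ an ideal, $E$ a projective $R[T]$-module of rank $n\ge3$, and $c\in E/JE$ a unimodular element. If the image of $c$ in $E\otimes (R/J)((Y))$ lifts to a unimodular element of $E\otimes R((Y))$, then $c$ lifts to a unimodular element of $E$.*

*In particular (take $J=R$), if $E\otimes R(T)$ has a unimodular element, then so does $E$.*

Write $\mu$ for the minimal number of generators. Murthy's conjecture [DTZ, Conjecture 1.1] asserts that an ideal $I$ of a polynomial ring over a field with $\operatorname{ht}I=\mu(I/I^2)=n$ has $\mu(I)=n$. To my knowledge, earlier counterexamples ([BS1, Example 3.15], [Ma2]) concern only the stronger assertion that *prescribed* generators of $I/I^2$ lift.

**Theorem C.**

1. *For every $n\ge2$, the Question has a negative answer for the polynomial ring $R$ in $2n-2$ variables over $\mathbb R$ and an ideal $I$ with $\dim R/(I\cap R)=n-1$.*
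2. *For every field $k$ and every $n\ge3$, the polynomial ring in $4n-1$ variables over $k$ has a prime ideal $\mathfrak P$ of height $n$, with smooth quotient, such that $\mathfrak P/\mathfrak P^2$ is free of rank $n$ but $\mu(\mathfrak P)>n$.*

**Corollary.** *Let $n\ge2$. The Question has an affirmative answer for all Noetherian rings of dimension $d$ if and only if $2n\ge d+3$.*

*Proof.* Suppose $2n\ge d+3$. Since $\operatorname{ht}(I\cap R)\ge n-1$, we have $\dim R/(I\cap R)\le d-n+1\le n-2$. So Theorem A applies if $n\ge3$. If $n=2$, then $\operatorname{ht}I>d$, so $I$ contains a monic polynomial and $\dim R[T]/I=0$. Mandal's theorem then applies.

If $d\ge 2n-2$, adjoin variables to the example of Theorem C(1). A lift over the larger ring would specialize to a lift over the original one. ∎

### Method

We prove Theorem B by constructing a unimodular element with a pole at $T=0$ over larger and larger closed subschemes of $\operatorname{Spec}R$. The new device is to carry along a lift of its Laurent expansion at $T=0$ to a *regular* ambient ring. Results for regular rings can then be used although $R$ is singular and $E$ is not extended.

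Working on $\mathbb P^1$ goes back to Horrocks and Quillen, and patching along analytic isomorphisms to Lindel and Vorst. Section 4 also uses an approximate basis in the manner of Lindel, an induction on generators in the manner of Elkik, and Quillen's partition of unity.

## 2. Preliminaries

Call a regular ring *unramified* if each of its local rings $(\Lambda,\mathfrak m)$ either contains a field or has residue characteristic $\ell\notin\mathfrak m^2$. A localization $\Lambda$ of an adic completion of a smooth $\mathbb Z$-algebra is unramified regular, because $\Lambda$ and all $\Lambda/\ell\Lambda$ are regular. Write $\mathrm{EL}_n$ for the elementary group and $\varepsilon_{ij}$ for the matrix units.

We use the following known results.

**(K1)** Let $\Lambda$ be unramified regular. Then projective $\Lambda[Y]$-modules are extended from $\Lambda$ (Lindel [Li], Popescu [Po]). Moreover $\mathrm{SL}_n(\Lambda[Y])=\mathrm{SL}_n(\Lambda)\,\mathrm{EL}_n(\Lambda[Y])$ for $n\ge3$ (Stavrova [St, Theorem 1.5]).

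**(K2)** Let $\Lambda$ be Noetherian, $P$ projective of rank $n$, $c_1\in P^*$ and $e\in\Lambda$. There is $c\in c_1+eP^*$ such that every prime containing $c(P)$ but not $e$ has height $\ge n$ (Eisenbud–Evans; see [BS2, Corollary 2.13]).

**(K3)** Let $\Lambda$ be Noetherian, $\mathfrak q$ an ideal, and $n\ge\max(3,\dim\Lambda+2)$. A unimodular row of length $n$ congruent to $(1,0,\dots,0)$ modulo $\mathfrak q^2$ is the first row of a matrix in the relative group $\mathrm{EL}_n(\Lambda,\mathfrak q^2)$ (Bass [Ba]). Such a matrix is a product of matrices $1+z\varepsilon_{ij}$ with $i\neq j$ and $z\in\mathfrak q$ (Tits [Ti]).

**(K4)** If $R$ is Noetherian, then $\dim R(T)=\dim R$ [La, IV.1.2].

**(K5)** For a field $k$ and $n\ge3$, the vector $(x_1,\dots,x_n)$ over $k[x,z]/(1-\sum_{i=1}^n x_iz_i)$ cannot be completed to an invertible matrix (Suslin [Su]; Mohan Kumar–Nori, see [Sw, §17]).

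We also use an elementary observation.

**(T)** An $R[T]$-submodule of $R((Y))$ which generates the unit ideal contains an element of $T^D(1+YR[[Y]])$ for some $D\ge 0$.

To see this, take a relation $\sum r_im_i=1$, truncate the series $r_i$ at high order, and multiply by a power of $T$. For an $R[T^{\pm1}]$-submodule one can take $D=0$, and the same then holds with $T$ and $Y$ interchanged.

**Lemma 1.** *Let $\mathfrak r$ be an ideal in the Jacobson radical of a ring $\Lambda$, and let $M$ be a projective $\Lambda[T^{\pm1}]$-module. Let $p:M\to\Lambda((Y))$ and $\pi:M\to\Lambda((T))$ be $\Lambda[T^{\pm1}]$-linear maps whose images generate the unit ideals. Call $b\in M$ adapted if it is unimodular, $p(b)\in\Lambda[[Y]]^\times$ and $\pi(b)\in\Lambda[[T]]^\times$. Then every element $\bar b\in M/\mathfrak rM$ adapted over $\Lambda/\mathfrak r$ lifts to an adapted element of $M$.*

*Proof.* The maps $p$ and $\pi$ induce a $\Lambda$-linear map
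$$\Phi:M\to V=\Lambda((Y))/\Lambda[[Y]]\ \oplus\ \Lambda((T))/\Lambda[[T]].$$
The module $V$ is free on the monomials $T^k$, $k\ne0$.

By (T) there are $m,m'\in M$ with $p(m)\in1+Y\Lambda[[Y]]$ and $\pi(m')\in1+T\Lambda[[T]]$. For $k\gg0$ we have $\Phi(T^km)=(T^k+\text{lower terms},\,0)$, and symmetrically for $T^{-k}m'$. So $\operatorname{coker}\Phi$ is a finite $\Lambda$-module. The elements $T^{\pm k}\bar b$, $k\ge1$, show in the same way that $\Phi$ is onto modulo $\mathfrak r$. By Nakayama's lemma, $\Phi$ is onto.

Any lift of $\bar b$ is mapped into $\mathfrak rV=\Phi(\mathfrak rM)$. So there is a lift $b$ with $\Phi(b)=0$. Then $p(b)$ and $\pi(b)$ are power series with invertible constant terms.

Let $\mathfrak o=\{\phi(b):\phi\in M^*\}$. Since $b\in\mathfrak oM$, the ideal $\mathfrak o$ generates the unit ideal in both Laurent series rings. By (T) it meets both $1+Y\Lambda[Y]$ and $1+T\Lambda[T]$. Hence $\Lambda[T^{\pm1}]/\mathfrak o$ is finite over $\Lambda$. It vanishes modulo $\mathfrak r$, so it is zero. Thus $b$ is unimodular. ∎

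**Lemma 2.** *Let $C\to\Lambda$ be a surjection of rings, $G$ a projective $C$-module, and $v\in G\otimes C((T))$ unimodular. Every $\pi\in G^*\otimes\Lambda[T^{\pm1}]$ with $\pi(v)\in1+T\Lambda[[T]]$ has a lift $\tilde\pi\in G^*\otimes C[T^{\pm1}]$ with $\tilde\pi(v)\in1+TC[[T]]$.*

*Proof.* Take any lift $\pi_1$, and let $z$ be the part of $\pi_1(v)-1$ in degrees $\le0$. It is a Laurent polynomial which vanishes over $\Lambda$. By truncation choose $\rho\in G^*\otimes C[T^{\pm1}]$ with $\rho(v)\in1+T^NC[[T]]$, where $N$ exceeds the pole order of $z$. Put $\tilde\pi=\pi_1-z\rho$. ∎

**Lemma 3.** *Let $C\to\Lambda$ be a surjection onto an unramified regular ring, $\mathfrak b\subseteq C$ an ideal, and $n\ge3$. Let $\beta\in\Lambda[T^{\pm1}]^n$ be unimodular, with $\beta_1\in u+Y\Lambda[Y]$ for a unit $u\in1+\mathfrak b\Lambda$. Then $\beta$ lifts to a unimodular $\tilde\beta\in C[T^{\pm1}]^n$ with $\tilde\beta_1\in1+\mathfrak b+YC[Y]$.*

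*Proof.* As $\beta_1\in\Lambda[[Y]]^\times$, there are Laurent polynomials $v_i$ with $\beta_i-v_i\beta_1\in Y\Lambda[Y]$ for $i\ge2$. These elementary operations lift to $C$ and fix the first coordinate. So we may assume that $\beta\in\Lambda[Y]^n$, with value $\beta(0)=(u,0,\dots,0)^t$ at $Y=0$. Then $\beta$ is unimodular over $\Lambda[Y]$.

By (K1), $\Lambda[Y]^n/\Lambda[Y]\beta$ is extended. Hence $\beta=g\,\beta(0)$ for some $g\in\mathrm{GL}_n(\Lambda[Y])$, and we may assume $g(0)=1$. Since $\Lambda$ is reduced, $\det g=1$. By (K1) again, $g\in \mathrm{EL}_n(\Lambda[Y])$.

Lift $g$ to $\tilde g\in\mathrm{EL}_n(C[Y])$, and lift $u,u^{-1}$ to $\tilde u,\tilde w\in1+\mathfrak b$. Then
$$\tilde\beta=\tilde g\,\tilde g(0)^{-1}\,(\tilde u,\ 1-\tilde u\tilde w,\ 0,\dots,0)^t$$
has the required properties. ∎

**Lemma 4.** *Let $S$ be Noetherian, $\mathfrak b$ an ideal, and $s\in S$. Let $A$ and $B$ be the completions of $S$ along $\mathfrak b$ and $\mathfrak b+sS$. Put $H=\bigcup_{m\ge1}(s^m+\mathfrak bA)$ and $\Lambda=H^{-1}B$. Then:*

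1. *$\mathfrak b\Lambda$ lies in the Jacobson radical of $\Lambda$;*
2. *$A/hA\to B/hB$ is bijective for every $h\in H$.*

*Proof.* Let $g\in s^m+\mathfrak bB$. The module $B/gB$ is $\mathfrak b$-adically separated, and modulo $\mathfrak b$ it equals $S/(\mathfrak b,s^m)$. Since $A$ is $\mathfrak b$-adically complete, $A\to B/gB$ is onto.

(1) Write $g=s^m+\sum j_i(x_i+gz_i)$ with $j_i\in\mathfrak b$, $x_i\in A$ and $z_i\in B$. Then $g(1-\sum j_iz_i)$ is the image of $s^m+\sum j_ix_i\in H$. So $g$ is a unit in $\Lambda$. Every element of $1+\mathfrak b\Lambda$ has the form $g/h$ for such a $g$ and some $h\in H$.

(2) The map is onto and flat. It is faithfully flat, because every maximal ideal of $A$ containing $h$ contains $\mathfrak b$ and $s$. So it is also injective. ∎

## 3. Proof of Theorem B

**Proposition 5.** *Let $R$ be a finitely generated ring, $J$ an ideal, $E$ a projective $R[T]$-module of rank $n\ge3$, and $c\in E/JE$ unimodular. Let $p\in E^*$ be such that $p(E)$ contains a monic polynomial and $p(c)$ is monic of degree $D$. Then $T^{-D}c$ lifts to a unimodular element of $E[T^{-1}]$.*

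(If $J=R$, the condition on $p(c)$ is vacuous.)

*Proof.* The scheme of idempotent matrices of given size and rank is smooth and affine over $\mathbb Z$. Adjoining variables to its coordinate ring, we obtain a smooth $\mathbb Z$-algebra $S$, a presentation $R=S/\mathfrak a$, and a projective $S$-module $F$ of rank $n$ with $F\otimes R\cong E/TE$. Lift this isomorphism to
$$\iota:E\otimes_{R[T]}R[[T]]\xrightarrow{\ \sim\ }F\otimes_SR[[T]].$$

Let $\mathfrak j\subseteq S$ be the preimage of $J$, and let $\mathfrak b$ be an ideal with $\mathfrak a\subseteq\mathfrak b\subseteq\mathfrak j$. For an $S$-algebra $C$ put $\bar C=C/\mathfrak bC$, which is an $R$-algebra. A *$\mathfrak b$-triple over $C$* consists of
$$b\in E\otimes_{R[T]}\bar C[T^{\pm1}],\qquad\pi\in F^*\otimes_S C[T^{\pm1}],\qquad\gamma\in F\otimes_S C[T^{\pm1}]$$
such that $b$ is unimodular and
$$p(b)\in1+Y\bar C[Y],\qquad\pi(\iota b)\in1+T\bar C[[T]],\qquad\pi(\gamma)\in1+TC[T].\tag{$*$}$$
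Triples are functorial in $C$. The role of $\gamma$ is to certify that $\pi$ is unimodular over $C((T))$.

**Claim.** *For every such $\mathfrak b$ there is a $\mathfrak b$-triple over the $\mathfrak b$-adic completion $A$ of $S$, with $b\equiv T^{-D}c$ modulo $\mathfrak j$.*

The case $\mathfrak b=\mathfrak a$ proves the proposition.

Suppose first that $\mathfrak b=\mathfrak j$. Lift the constant term of $\iota c$ to $\gamma_0\in F\otimes A$. This element is unimodular, so there is $\pi_0$ with $\pi_0(\gamma_0)=1$. Take the triple $(T^{-D}c,\ T^D\pi_0,\ T^{-D}\gamma_0)$.

Now let $\mathfrak b\subsetneq\mathfrak j$. By Noetherian induction, assume the Claim for all strictly larger ideals contained in $\mathfrak j$.

**Step 1: a triple over a further completion.** Let $s\in\mathfrak j\setminus\mathfrak b$ be arbitrary, and let $B$ be the completion of $S$ along $\mathfrak b+sS$. By induction there is a $(\mathfrak b+sS)$-triple over $B$ as in the Claim.

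Apply Lemma 1 to the ring $\bar B$, the ideal $s\bar B$, and the maps $p$ and $\pi\iota$. This lifts the first entry of the triple to an adapted element $b\in E\otimes\bar B[T^{\pm1}]$. Rescale $b$, then $\pi$, then $\gamma$, by units congruent to $1$ modulo $s$, so that $(*)$ holds. We obtain a $\mathfrak b$-triple
$$y=(b,\pi,\gamma)\ \text{ over }B,\qquad b\equiv T^{-D}c\pmod{\mathfrak j}.$$

If $s$ can be chosen in $\sqrt{\mathfrak b}$, then $A=B$ and we are done. So assume from now on that $\mathfrak j\cap\sqrt{\mathfrak b}=\mathfrak b$.

**Step 2: choice of $s$.** Some minimal prime $\mathfrak p$ over $\mathfrak b$ does not contain $\mathfrak j$. Localizing the equality $\mathfrak j\cap\sqrt{\mathfrak b}=\mathfrak b$ shows that $K=\bar S_{\mathfrak p}$ is a field.

The form $p$ is nonzero over the principal ideal domain $K[T]$. So $E\otimes K[T]$ has a basis $e_1,\dots,e_n$ with $p(e_1)$ monic and $p(e_i)=0$ for $i\ge2$. The constant terms of the $\iota e_i$ lift to a basis of $F_{\mathfrak p}$.

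Choose $s\in\mathfrak j\setminus\mathfrak p$ such that these two bases, with these properties, exist over $\bar S_s[T]$ and $S_s$ respectively. Lifting the remaining coefficients of the $\iota e_i$ arbitrarily gives a basis $\theta_1,\dots,\theta_n$ of $F\otimes S_s[[T]]$.

Multiply all $e_i$ and $\theta_i$ by $T^{-\deg p(e_1)}$. We now have bases $(e_i)$ of $E\otimes\bar S_s[T^{\pm1}]$ and $(\theta_i)$ of $F\otimes S_s((T))$ with
$$\theta_i\equiv\iota e_i\pmod{\mathfrak b},\qquad p(e_1)\in1+Y\bar S_s[Y],\qquad p(e_i)=0\quad(i\ge2).$$
For this $s$, take $y$ from Step 1, and take $H$ and $\Lambda$ from Lemma 4. The $S_s$-algebra $\Lambda$ is unramified regular.

**Step 3: over $\Lambda$, the triple $y$ belongs to a polynomial family.** Write $b=\sum\bar\beta_ie_i$ over $\bar\Lambda$. Then $\bar\beta$ is unimodular and $\bar\beta_1\in1+Y\bar\Lambda[Y]$.

By Lemma 4(1), we may apply Lemma 1 to the ideal $\mathfrak b\Lambda$, the module $\Lambda[T^{\pm1}]^n$, and the maps $\beta\mapsto\beta_1$ and $\beta\mapsto\pi(\sum\beta_i\theta_i)$. After rescaling by an element of $1+\mathfrak b\Lambda$, we get a unimodular lift $\beta$ of $\bar\beta$ with
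$$\beta_1\in1+\mathfrak b\Lambda+Y\Lambda[Y],\qquad\pi\Big(\sum\beta_i\theta_i\Big)\in1+T\Lambda[[T]].$$

Let $C\to\Lambda$ be a surjection from a polynomial ring over $S_s$, in possibly infinitely many variables. Lift $\beta$ to $\tilde\beta$ by Lemma 3, using the ideal $\mathfrak bC$. Put
$$\tilde b=\sum\tilde\beta_ie_i\in E\otimes\bar C[T^{\pm1}],\qquad v=\sum\tilde\beta_i\theta_i\in F\otimes C((T)).$$
Both are unimodular. Moreover $p(\tilde b)\in1+Y\bar C[Y]$, and $v\equiv\iota\tilde b$ modulo $\mathfrak b$.

By Lemma 2, lift $\pi$ to $\tilde\pi$ with $\tilde\pi(v)\in1+TC[[T]]$. Then $\tilde\pi$ is unimodular over $C((T))$. By Lemma 2 again, lift $\gamma$ to $\tilde\gamma$ with $\tilde\pi(\tilde\gamma)\in1+TC[T]$.

Thus $\tilde y=(\tilde b,\tilde\pi,\tilde\gamma)$ is a $\mathfrak b$-triple over $C$ with the same image over $\Lambda$ as $y$. Only finitely many variables occur in it. So we have a $\mathfrak b$-triple $\tilde y(x)$ over $S_s[x_1,\dots,x_m]$ and a point $\xi\in\Lambda^m$ with $\tilde y(\xi)=y$ over $\Lambda$.

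**Step 4: descent to $A$.** Triples over an $S$-algebra $C'$ are elements of $M_{C'}=M\otimes_SC'$, where
$$M=(E/\mathfrak bE)[T^{-1}]\oplus(F^*\oplus F)[T^{\pm1}].$$
Choose $h\in H$, divisible by $s$, such that $\xi$ comes from $B_h^m$ and $\tilde y(\xi)=y$ holds in $M_{B_h}$. Since $A$ is Noetherian, there is $N\ge1$ for which the maps
$$A\to A_h\times A/h^NA,\qquad\bar A\to\bar A_h\times\bar A/h^N\bar A\tag{$**$}$$
are injective.

By Lemma 4(2), for every $L$ there is $\xi'\in A_h^m$ with $\xi'-\xi$ in the image of $h^LB^m$. Since $\tilde y$ is a polynomial, for $L$ large the difference $\tilde y(\xi')-y$ lies in the image of $h^NM_B$. Fix such a $\xi'$. Also choose $y_0\in M_A$ with $y_0\equiv y$ modulo $h^NM_B$.

Every element of $Q=\operatorname{coker}(h^NM_A\to M_{A_h})$ is killed by a power of $h$. So Lemma 4(2) gives
$$Q\cong Q\otimes_AB=\operatorname{coker}(h^NM_B\to M_{B_h}).$$
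The class of $\tilde y(\xi')-y_0$ in $Q$ is therefore zero. Hence there is $y'\in y_0+h^NM_A$ whose image in $M_{A_h}$ is $\tilde y(\xi')$.

The element $y'$ is a triple over $A_h$. It is also a triple over $A/h^NA=B/h^NB$, where it equals $y$. The conditions $(*)$ are equations on coefficients, so they hold over $A$ by $(**)$. The first entry of $y'$ is unimodular, because it is so modulo $h$ and after inverting $h$. It is congruent to $T^{-D}c$ modulo $\mathfrak j$, because $h\in\mathfrak jA$. This proves the Claim. ∎

*Proof of Theorem B.* Let $a\in E\otimes R((Y))$ be the given unimodular lift. By (T) there is $p\in E^*$ with $p(a)\in T^D(1+YR[[Y]])$. Then $p(c)$ is monic of degree $D$. The ideal $p(E)$ generates the unit ideal of $R((Y))$, so it contains a monic polynomial by (T).

The data $E,c,p$, with these properties, are defined over a finitely generated subring $R_0$, with $J\cap R_0$ in place of $J$. So we may assume that we are in the situation of Proposition 5.

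Let $U$ be a new variable. Extend scalars along $R[T]\to R[U][T]$, $T\mapsto T+U-1$. This preserves monic polynomials in $T$. Apply Proposition 5 over $R[U]$ with the ideal $J[U]$, and then set $T=1$. The composite $R[T]\to R[U]$ is the isomorphism $T\mapsto U$. So the result is a unimodular element of $E$ lifting $c$. ∎

## 4. Proof of Theorem A

Let $P$ be a projective module. For $p\in P$ and $\alpha\in P^*$, write $p\otimes\alpha$ for the endomorphism $x\mapsto\alpha(x)p$. For $\alpha,\beta\in P^*$ put
$$\nu(p,\alpha,\beta)=p\otimes\big(\alpha(p)\beta-\beta(p)\alpha\big).$$
These endomorphisms have square zero, and their scalar multiples have the same form. Let $\mathcal T(P)$ be the group generated by all $1+\nu(p,\alpha,\beta)$. The parameters are unconstrained, so $\mathcal T(P)\to\mathcal T(P/\mathfrak qP)$ is onto for every ideal $\mathfrak q$.

**Lemma 6.** *Let $\Lambda$ be Noetherian and $P$ projective of rank $n\ge\max(3,\dim\Lambda+2)$. Let $a,c\in P^*$ have the same image $I$, and suppose $a-c\in I^2P^*$. Then $c\in a\,\mathcal T(P)$.*

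*Proof.* Suppose first that $I$ is nilpotent. Let $\mathfrak s\subseteq \operatorname{End}P$ be the span of the $\nu(p,\alpha,\beta)$. We claim that $I^2P^*\subseteq a\circ(I\mathfrak s)$.

This can be checked locally, so let $(e_i)$ be a basis and write $a=\sum a_ie_i^*$. The elements $\nu(e_i,e_i^*,e_j^*)$ and $\nu(e_i+e_j,e_j^*,e_i^*)$, for $i\ne j$, span the traceless matrices. The claim follows from the identities, valid for $i\ne j$,
$$a_ka_ie_j^*=a\circ(a_k\varepsilon_{ij}),\qquad a_j^2e_j^*=a\circ\big(a_j(\varepsilon_{jj}-\varepsilon_{ii})+a_i\varepsilon_{ji}\big).$$

If $c-a\in I^{m+1}P^*$ with $m\ge1$, the claim gives $c-a=a\sum z_l\nu_l$ with $z_l\in I^m$. Then $c-a\prod(1+z_l\nu_l)\in I^{2m+1}P^*$. Iterating proves the lemma in this case.

Now suppose that $I$ is not nilpotent. By Noetherian induction, assume the lemma for all proper quotients of $\Lambda$. Take a prime $\mathfrak p\not\supseteq I$. Then $c$ is part of a basis of $P_{\mathfrak p}^*$. Clearing denominators, we find $s\in I\setminus\mathfrak p$ and maps $\psi=(\psi_1,\dots,\psi_n):P\to\Lambda^n$ and $\phi:\Lambda^n\to P$ with
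$$\psi_1=c,\qquad\phi\psi=s,\qquad\psi\phi=s.$$

By the lemma for $\Lambda/s^5\Lambda$, we may assume $a=c+s^5\epsilon$ with $\epsilon\in P^*$. Then $a=v\psi$, where $v=e_1^*+s^4\epsilon\phi$. The row $v$ is unimodular, since it is so modulo $s$ and after inverting $s$. By (K3), $v=e_1^*g$, where $g$ is a product of matrices $1+s^2z\varepsilon_{ij}$ with $i\ne j$. Finally
$$(1+s^2z\varepsilon_{ij})\,\psi=\psi\,\big(1+\nu(\phi e_i,\,z\psi_i,\,\psi_j)\big).$$
Hence $a=e_1^*g\psi\in c\,\mathcal T(P)$. ∎

*Proof of Theorem A.* Put $E=P^*$, $J=I\cap R=(s_1,\dots,s_r)$ and $\mathfrak c=(s_1^3,\dots,s_r^3)$. Let $a\in E\otimes R(T)$ be the given surjective lift of $\omega$.

**Step 1: a solution modulo $\mathfrak c$.** Lift $\omega$ to a map $c_1:P\to I$. By Nakayama's lemma, $I=c_1(P)+(e)$ for some $e\in I^2$.

Since $\dim(R/\mathfrak c)[T]<n$, (K2) gives $c\in c_1+eE$ such that every prime containing $c(P)+\mathfrak c[T]$ contains $e$, and hence $I$. At such a prime $c(P)$ and $I$ agree, because $c$ lifts $\omega$. Therefore
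$$c(P)+\mathfrak c[T]=I.$$

By (K4), Lemma 6 applies to $a$ and $c$ over $R(T)/\mathfrak cR(T)=(R/\mathfrak c)(T)$. After composing $a$ with an element of $\mathcal T(P\otimes R(T))$, we may assume $a\equiv c$ modulo $\mathfrak c$.

**Step 2: removing the error terms.** Let $u$ be a new variable. We prove the following statement by induction on $i=0,\dots,r$.

> There are $t\in1+J$ and $\tilde a\in E\otimes R[u]((Y))$, with image ideal $I\,R[u]((Y))$, whose specialization at $u=1/t$ has the form
> $$c'+\sum_{j>i}s_j^3\epsilon_j,\qquad c'\in c+J^2E_t,\quad\epsilon_j\in E\otimes R_t((Y)).$$

For $i=0$ this holds by Step 1, with $t=1$. We may always *enlarge* $t$, that is, replace it by $tt'$ with $t'\in1+J$, on substituting $t'u$ for $u$.

Assume the statement for $i-1$, and now let $a$ denote the specialization of $\tilde a$. Put
$$s=s_i,\qquad\epsilon=\epsilon_i,\qquad c^\sharp=a-s^3\epsilon=c'+\sum_{j>i}s_j^3\epsilon_j.$$
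Since $s\in I$, there is $\tilde p\in P\otimes R[u]((Y))$ with $\tilde a(\tilde p)=s$. Let $p$ be its specialization, and put $w=1-s^2\epsilon(p)$. Then $c^\sharp(p)=sw$.

Consider the $R_t$-linear map
$$\Phi:R_t[T]\oplus E_t\to R_t((Y))/YR_t[[Y]]\cong R_t[T],\qquad(\varphi,e)\mapsto\varphi w+e(p).$$
The series $\varphi w+e(p)$ generate the unit ideal of $R_t((Y))$, because $w+s^2\epsilon(p)=1$. By (T), $\operatorname{coker}\Phi$ is a finite $R_t$-module. It vanishes modulo $s$, since $w\equiv1$. So it is killed by an element of $1+J$, and after enlarging $t$ the map $\Phi$ is onto.

Choose $(\varphi,e)$ with $\varphi w+e(p)-\epsilon(p)\in YR_t[[Y]]$, and put
$$\eta=\varphi c^\sharp+se-s\epsilon.$$
Then $\eta(p)\in YR_t[[Y]]$.

Lift $\eta$ to $\tilde\eta\in E\otimes R[u]((Y))$. Let $z\in R[u][T]$ be the polynomial part of $\tilde\eta(\tilde p)$, so that $z$ specializes to $0$. The form $\zeta=s\tilde\eta-z\tilde a$ satisfies
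$$\zeta(\tilde p)=s\big(\tilde\eta(\tilde p)-z\big)\in YR[u][[Y]].$$
Hence $1+\tilde p\otimes\zeta$ is an automorphism, its determinant being the unit $1+\zeta(\tilde p)$.

Replace $\tilde a$ by $\tilde a\circ(1+\tilde p\otimes\zeta)=\tilde a+s\zeta$. This does not change the image ideal. The new specialization is
$$a+s^2\eta=(1+s^2\varphi)\,c^\sharp+s^3e,$$
which has the required form. This completes the induction.

**Step 3: a solution near $V(J)$.** For $i=r$, the specialization of $\tilde a$ is an element $c'\in c+J^2E_t$. Put $N=I_t/c'(P_t)$.

Step 1 and the inclusion $J^2\subseteq JI$ give $N=JN$. The map $R_t[T]\to R_t((Y))$ is flat, and $c'(P_t)$ generates $IR_t((Y))$. Hence $N\otimes R_t((Y))=0$. So the annihilator of $N$ generates the unit ideal of $R_t((Y))$, and by (T) it contains a monic polynomial.

Thus $N$ is finite over $R_t$, and $N=JN$. After enlarging $t$ we have $N=0$, that is, $c'(P_t)=I_t$.

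**Step 4: a global solution.** Put $s=1-t\in J$. Then $\tilde a$ is unimodular over $R_s[u]((Y))$, and $c'$ is unimodular in $E_{st}$. Apply Theorem B to the ring $R_s[u]$ and the ideal $(tu-1)$, whose quotient is $R_{st}$. We get a unimodular element $\tilde b(u)\in E_s[u]$ with $\tilde b(1/t)=c'$.

Put $u_m=1+s+\dots+s^{m-1}$, so that $u_m-1/t=-s^m/t$. For $m$ large, there is therefore $e\in E_t$ with
$$\tilde b(u_m)=c'+s^2e\quad\text{in }E_{st}.$$
So $\tilde b(u_m)\in E_s$ and $c'+s^2e\in E_t$ glue to an element $b\in E$.

Since $t$ is a unit modulo $J^2$, we have $b\equiv c$ modulo $J^2E$. Hence $b$ maps $P$ into $I$ and lifts $\omega$. At primes not containing $s$, the element $b$ is unimodular. At primes containing $s$, we have locally $I=b(P)+(s^2)= b(P)+sI$, and Nakayama's lemma applies. Thus $b(P)=I$. ∎

## 5. Proof of Theorem C

The examples are algebraic versions of two linked spheres. Let $A_0=k[x_1,\dots,x_n,z_1,\dots,z_m]$, and let $q\in1+(x_1,\dots,x_n)A_0$ be nonconstant. In $A=A_0[y_2,\dots,y_n]$ put
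$$I_1=(q,y_2,\dots,y_n),\qquad I_2=(x_1,\dots,x_n),\qquad I=I_1\cap I_2.$$
The ideals $I_1$ and $I_2$ are comaximal complete intersections. So $I=I_1I_2$ has height $n$, and $I/I^2=I_1/I_1^2\oplus I_2/I_2^2$ is free of rank $n$ over $A/I$.

Suppose that $I=(F_1,\dots,F_n)$. Setting $y=0$ maps $I$ onto $q\cdot(x_1,\dots,x_n)$. Hence there are $G_i,H_{ij}\in A_0$ with
$$F_i\equiv qG_i+\sum_{j\ge2}H_{ij}y_j\pmod{(y)^2},\qquad(G_1,\dots,G_n)=(x_1,\dots,x_n)A_0.$$
The $F_i$ generate $I_1/I_1^2$, which has the basis $q,y_2,\dots,y_n$. Therefore
$$\text{the matrix }(G\mid H)\text{ is invertible over }A_0/qA_0.\tag{$\dagger$}$$

**Proof of (1).** Take $k=\mathbb R$, $m=0$ and $q=1-\sum x_i^2$. Put $T=x_1$, and let $R$ be the polynomial ring in the other $2n-2$ variables. The ideal $I$ contains the monic polynomial $-x_1q$. So $IR(T)=R(T)$, and the hypothesis of the Question holds for every choice of the $f_i$. Also $\dim R/(I\cap R)=\dim A/I=n-1$.

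Choose a basis $f_1,\dots,f_n$ of $I/I^2$ whose component in $I_1/I_1^2$ is $q,y_2,\dots,y_n$. If generators $F_i$ lifted it, then $G$ would equal $(1,0,\dots,0)$ on the unit sphere. But the map $G:\mathbb R^n\to\mathbb R^n$ vanishes only at the origin, and its derivative there is invertible. So $G/|G|$ has degree $\pm1$ on the unit sphere, a contradiction. ∎

For $n=3$, this degree computation contradicts $(\dagger)$ for *any* three generators, since $\pi_2(\mathrm{GL}_3(\mathbb R))=0$. So the ideal
$$(x_1^2+x_2^2+x_3^2-1,\ y_2,\ y_3)\cap(x_1,x_2,x_3)\subset\mathbb R[x_1,x_2,x_3,y_2,y_3]$$
is already a counterexample to Murthy's conjecture.

**Proof of (2).** Let $k$ be any field, $n\ge3$, $m=n$ and $q=1-\sum x_iz_i$. We first show that $\mu(I)>n$.

Otherwise we have $G$ as above. Write $G=M(x,z)\,x$ for a square matrix $M$. Since the $G_i$ generate $(x)$, the matrix $M(0,z)$ is invertible. Consider the column
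$$G_\lambda=M(\lambda x,z)\,x\quad\text{over }(A_0/qA_0)[\lambda].$$
It is unimodular. Indeed, $x\ne0$ in every residue field. Where $\lambda=0$, the column is $M(0,z)x\ne0$. Where $\lambda\ne0$, we have $\lambda G_\lambda=G(\lambda x,z)\ne0$.

The ring $A_0/qA_0$ is smooth over $k$, so the cokernel of $G_\lambda$ is extended by (K1). It is free at $\lambda=1$ by $(\dagger)$, hence also at $\lambda=0$. Thus $M(0,z)x$, and therefore $x$, can be completed to an invertible matrix. This contradicts (K5).

To obtain a prime ideal, we use the universal form of the deformation in the moving lemma of [DTZ, §2]. Write $I=(f_1,\dots,f_n)+I^2$. By Nakayama's lemma there are $e,g_i\in A$ with $I=(f_1,\dots,f_n,e)$ and $e(1-e)=\sum f_ig_i$. Let $\mathfrak P$ be the kernel of the $A$-algebra map
$$A[w_1,\dots,w_n]\to A_{1-e},\qquad w_i\mapsto f_i/(1-e)^2.$$
This map is onto, since $1+\sum g_iw_i\mapsto1/(1-e)$. So $\mathfrak P$ is a prime of height $n$, with smooth quotient, in a polynomial ring in $4n-1$ variables.

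The element $1-e$ is a unit modulo $\mathfrak P$, and $\mathfrak P_{1-e}$ is generated by the regular sequence $w_i-f_i/(1-e)^2$. Hence $\mathfrak P/\mathfrak P^2$ is free of rank $n$.

Finally, $A[w]/(\mathfrak P,w)=A_{1-e}/(f_1,\dots,f_n)=A/I$. So setting $w=0$ maps $\mathfrak P$ onto $I$, and $\mu(\mathfrak P)\ge\mu(I)>n$. ∎

## References

- [Ba] H. Bass, *K-theory and stable algebra*, Publ. Math. IHÉS 22 (1964).
- [BD] S. Banerjee, M. K. Das, *Splitting criteria for projective modules over polynomial algebras*, arXiv:2206.06819.
- [BK] S. M. Bhatwadekar, M. K. Keshari, *A question of Nori: projective generation of ideals*, K-Theory 28 (2003).
- [BS1] S. M. Bhatwadekar, R. Sridharan, *Projective generation of curves in polynomial extensions of an affine domain and a question of Nori*, Invent. Math. 133 (1998).
- [BS2] S. M. Bhatwadekar, R. Sridharan, *The Euler class group of a Noetherian ring*, Compositio Math. 122 (2000).
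- [BS3] S. M. Bhatwadekar, R. Sridharan, *On a question of Roitman*, J. Ramanujan Math. Soc. 16 (2001).
- [D] M. K. Das, *The Euler class group of a polynomial algebra*, J. Algebra 264 (2003).
- [DTZ] M. K. Das, S. Tikader, Md. A. Zinna, *"$\mathbb P^1$-gluing" for local complete intersections*, arXiv:1709.08627.
- [KT] M. K. Keshari, S. Tikader, *Monic inversion principle and complete intersection*, arXiv:2307.02441.
- [La] T. Y. Lam, *Serre's Problem on Projective Modules*, Springer, 2006.
- [Li] H. Lindel, *On the Bass–Quillen conjecture concerning projective modules over polynomial rings*, Invent. Math. 65 (1981).
- [Ma1] S. Mandal, *On efficient generation of ideals*, Invent. Math. 75 (1984).
- [Ma2] S. Mandal, *An example in complete intersections and an erratum*, arXiv:1702.00087.
- [MK] N. Mohan Kumar, *On two conjectures about polynomial rings*, Invent. Math. 46 (1978).
- [Po] D. Popescu, *Polynomial rings and their projective modules*, Nagoya Math. J. 113 (1989).
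- [St] A. Stavrova, *Chevalley groups of polynomial rings over Dedekind domains*, J. Group Theory 23 (2020); arXiv:1812.04326.
- [Su] A. A. Suslin, *Mennicke symbols and their applications in the K-theory of fields*, in Lecture Notes in Math. 966, Springer, 1982.
- [Sw] R. G. Swan, *Vector bundles, projective modules and the K-theory of spheres*, in Ann. of Math. Studies 113, Princeton, 1987.
- [Ti] J. Tits, *Systèmes générateurs de groupes de congruence*, C. R. Acad. Sci. Paris 283 (1976).
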